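\documentclass[a4paper,12pt]{article}

\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ed}{\mathrm{e}}
\newcommand{\Const}{\mathrm{C}}
\newcommand{\Proba}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\imag}{\mathrm i}
\newcommand{\randomt}{{\mathsf t}}
\newcommand{\har}{{\mathrm{har}}}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\mon}{{\mathfrak m}}

\begin{document}

\title{Slow Decay of the Wave Packet Maximum in Disordered Chains with Arbitrary Harmonic Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We bound from below the maximum $M(t)$ of the energy density in the disordered Klein-Gordon and nonlinear Schr\"odinger chains, with no smallness assumption on the couplings or on the data. Almost surely, every nonzero solution of finite energy obeys $M(t)\ge\exp(-\Const\sqrt{\ln t\,\ln\ln t})$ at all large times, so that its participation number cannot grow as a power of time. A sub-power law bound was previously known in the absence of harmonic coupling. In that case we improve it from $\exp(-2(\ln t)^{3/4})$ to $\exp(-\Const\sqrt{\ln t})$.
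\end{abstract}

\section{Introduction}

A finite amount of energy placed in a disordered harmonic chain stays localized forever \cite{anderson,KS}. What happens when the chain is anharmonic has been debated for a long time. The two standard models are the disordered Klein-Gordon (KG) chain and the disordered nonlinear Schr\"odinger (DNLS) chain, also called the nonlinear Anderson model.

Simulations of these models show spreading according to a power law \cite{PS,FKS,SKKF}. If $H_x$ denotes the energy at site $x$ and $H$ the total energy, the participation number
\[
 r_2(t)\;=\;H^2\Big/\sum_{x\in\Z}H_x^2(t)
\]
is reported to grow like $t^{1/6}$. Perturbative arguments predict instead that the spreading is eventually slower than any power \cite{fishman,basko}. Most rigorous results cannot decide between the two scenarios. They concern special solutions \cite{FSW}, finite time windows \cite{BFG,WZ,CSZ}, or chains at positive temperature \cite{huveneers,DHP}. The bounds on the second moment in \cite{BW} and in the preprint \cite{CS} cover all times, but they require small couplings and are themselves power laws.

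The closest result to ours is due to De Roeck, Giacomin, Hannani and Huveneers \cite{DGHH}. They proposed to study $M(t)=\max_xH_x(t)$, which controls the participation number through $r_2\le H^2/M^2$. Their observation is that $M$ can only decay by passing through a regime where the whole chain is weakly anharmonic. For compactly supported data of any energy, they proved that
\begin{equation}\label{eq:old}
 M(t)\;\ge\;\ed^{-2(\ln t)^{3/4}}
\end{equation}
after a random time with finite moments. Their theorem is set in the atomic limit, where neighboring sites have no harmonic coupling. It therefore does not cover the chains in which the law $t^{1/6}$ is observed.

The obstacle to including a harmonic coupling is a problem of small denominators. The frequencies of the linear system are no longer independent: they are the eigenvalues of an Anderson operator (DNLS) or their square roots (KG), and one must bound their integer combinations from below. Klopp \cite{klopp} treated pairs of eigenvalues by comparing their gradients with respect to the potential. De Roeck, Huveneers and Pro\'sniak \cite{DHP} treated combinations of any fixed order for the KG chain. They point out that their argument relies on the square root and does not apply to the DNLS chain.

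In this paper, we prove a small denominator bound for both chains, at any strength of the disorder and with the optimal dependence on the order (Theorem~\ref{th:denominators}). We deduce a sub-power law bound on $M(t)$ for every harmonic coupling and for all data of finite energy at once (Theorem~\ref{th:main}). It is stronger than \eqref{eq:old}, and it shows that the observed growth of $r_2(t)$ cannot persist as $t\to\infty$. From \cite{DGHH} we borrow the observation above, and from \cite{huveneers,DHP,DGHH} the decomposition of the energy current. The main new tool is a differential identity for the Green function, derived in Section~\ref{sec:identity}.

\section{Model and Results}

The phase space is $\ell^2(\Z,\R^2)$, with elements $w=(w_x)_{x\in\Z}$, $w_x=(q_x,p_x)$. The Hamiltonian is $H=\sum_xH_x$, where
\begin{equation}\label{eq:KG}
 H_x\;=\;\frac{p_x^2}2+\frac{V_xq_x^2}2+\frac J2(q_x-q_{x+1})^2+\frac{g_0}4q_x^4+\frac g4(q_x-q_{x+1})^4
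\end{equation}
for the KG chain, and
\begin{equation}\label{eq:DNLS}
 H_x\;=\;V_x|\psi_x|^2+J|\psi_x-\psi_{x+1}|^2+\frac{g_0}4|\psi_x|^4+\frac g4|\psi_x-\psi_{x+1}|^4
\end{equation}
for the DNLS chain, with $\psi_x=(q_x+\imag p_x)/\sqrt2$. The couplings $J,g_0,g\ge0$ are arbitrary. The $V_x$ are i.i.d., and have a bounded density that vanishes outside $[V_-,V_+]\subset(0,\infty)$.

The equations of motion are $\dot q=\nabla_pH$, $\dot p=-\nabla_qH$. For \eqref{eq:DNLS} they read $\imag\dot\psi=\nabla_{\overline\psi}H$. Since $H$ is conserved and controls the $\ell^2$ norm, solutions exist for all $t\in\R$. Along a solution, $\dot f=\{H,f\}$, where $\{f_1,f_2\}=\nabla_pf_1\cdot\nabla_qf_2-\nabla_qf_1\cdot\nabla_pf_2$. We set
\[
 M(t)\;=\;\max_{x\in\Z}H_x(t),\qquad
 \Theta(t)\;=\;\begin{cases}\sqrt{\ln t}&\text{if }J=0,\\[2pt] \sqrt{\ln t\,\ln\ln t}&\text{if }J>0.\end{cases}
\]
A \emph{constant} is a positive number determined by $J,g_0,g$ and the law of $V_0$. Constants never depend on the initial data. Those written $\Const$ or $c$ may change from line to line.

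\begin{theorem}\label{th:main}
For both chains, there are a constant $\Const_0$ and a function $\randomt^*\ge3$ of the disorder, with $\E[(\randomt^*)^a]<\infty$ for all $a>0$, such that the following holds. Given $x_0\in\Z$ and $0<E_0\le E_1$, there is a deterministic time $t_0$ such that every solution with $H\le E_1$ and $H_{x_0}(0)\ge E_0$ satisfies
\[
 t\;\ge\;\max\{\randomt^*,t_0\}\qquad\Rightarrow\qquad M(t)\;\ge\;\ed^{-\Const_0\Theta(t)}.
\]
In particular, almost surely, every nonzero solution in $\ell^2$ satisfies this bound for all large $t$.
\end{theorem}

\begin{remark}
The setting of \cite{DGHH} is $J=g_0=0$, with data supported in a fixed interval $I_0$ and $M(0)=H_0(0)=E_0$. Taking $x_0=0$ and $E_1=(|I_0|+1)E_0$, we see that the exponent $3/4$ in \eqref{eq:old} is replaced by $1/2$. We do not claim that $1/2$ is optimal: the heuristic analysis in \cite{basko} points to $1/3$. We also make no statement about the second moment of the packet.
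\end{remark}

\begin{remark}
For the DNLS chain with $g=0$, the substitution $\psi_x\mapsto(-1)^x\ed^{-\imag\omega t}\overline\psi_x$ changes $(V_x,g_0)$ into $(\omega-4J-V_x,-g_0)$, and $\psi_x\mapsto\ed^{-\imag\omega t}\psi_x$ shifts the potential. Hence, for any bounded and compactly supported density and for either sign of $g_0$, almost surely every nonzero solution satisfies $\max_x|\psi_x(t)|^2\ge\ed^{-\Const\Theta(t)}$ for large $t$.
\end{remark}

Our second result concerns the linear system. Let $h_L$ be the Anderson operator on $\{1,\dots,L\}$,
\[
 (h_L\phi)(x)\;=\;(V_x+2J)\phi(x)-J\phi(x-1)-J\phi(x+1),\qquad\phi(0)=\phi(L+1)=0,
\]
with eigenvalues $\lambda_i$ and real orthonormal eigenvectors $\phi_i$. If $J>0$, the eigenvalues are simple and we list them in increasing order. If $J=0$, we take $\lambda_i=V_i$ and $\phi_i=1_{\{i\}}$. The \emph{frequencies} are $\nu_i=\sqrt{\lambda_i}$ for the KG chain and $\nu_i=\lambda_i$ for the DNLS chain. For integer vectors we write $|k|=\sum_i|k_i|$.

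\begin{theorem}\label{th:denominators}
Let $J>0$. There are constants $\Const_1,\Const,c$ such that, for all integers $1\le m\le cL$,
\[
 \Proba\Big(|k\cdot\nu|\ge L^{-\Const_1m}\ \text{ for all }k\in\Z^L\text{ with }0<|k|\le m\Big)\;\ge\;1-\frac{\Const}{L}.
\]
\end{theorem}

\begin{remark}
Among the $\binom Lm\ge(L/m)^m$ sums of $m$ distinct frequencies, two differ by at most $\Const m/\binom Lm$. So for $2\le m\le\sqrt L$, the threshold in Theorem~\ref{th:denominators} is optimal up to the value of $\Const_1$.
\end{remark}

Sections~\ref{sec:apriori} and \ref{sec:decomposition} are deterministic. Theorem~\ref{th:denominators} is proved in Section~\ref{sec:proba} and Theorem~\ref{th:main} in Section~\ref{sec:conclusion}.

\section{A Priori Bounds}\label{sec:apriori}

\subsection{Local Energy and Current}

In both chains, $H_x$ depends only on $w_x$ and $w_{x+1}$, and
\begin{equation}\label{eq:coercive}
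 |w_x|^2\;\le\;\Const H_x.
\end{equation}
The function $M$ is continuous, because $t\mapsto w(t)$ is continuous in $\ell^2$. The current $j_x=\{H_{x-1},H_x\}$ satisfies
\begin{equation}\label{eq:continuity}
 \dot H_x\;=\;j_x-j_{x+1}.
\end{equation}
It is a polynomial in $w_{x-1},w_x,w_{x+1}$ with bounded coefficients, whose terms have degree $2$, $4$ or $6$.

\subsection{Influence of Remote Disorder}

The following standard estimate will allow us to modify the potential far from the origin.

\begin{lemma}\label{lem:cone}
Let $V$ and $\tilde V$ be potentials with values in $[V_-,V_+]$ that agree on $[-R,R]$. Let $w$ and $\tilde w$ be corresponding solutions, with $H(w)\le E_1$ and $w(t)=\tilde w(t)$ for some $t\ge0$. There is a number $K$, depending only on $E_1$ and on the parameters of the model, such that
\[
 |w_x(0)-\tilde w_x(0)|\;\le\;\ed^{Kt+|x|-R}\qquad\text{for all }x\in\Z.
\]
\end{lemma}

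\begin{proof}
The energy of $\tilde w$ is at most $E_1V_+/V_-$. By \eqref{eq:coercive}, both solutions are bounded in terms of $E_1$, uniformly in space and time. The equations of motion are polynomial, so
\[
 |\dot w_x-\dot{\tilde w}_x|\;\le\;K'\sum_{|y-x|\le1}|w_y-\tilde w_y|+K'1_{\{|x|>R\}}
\]
for some $K'=K'(E_1)$. Thus $f(s)=\ed^{-R}+\sum_x\ed^{-|x|}|w_x(s)-\tilde w_x(s)|$ satisfies $f(s)\le\ed^{-R}+K\int_s^tf$ for $s\le t$. Gr\"onwall's inequality gives $f(0)\le\ed^{Kt-R}$.
\end{proof}

\section{Approximate Decomposition of the Current}\label{sec:decomposition}

Given an integer $n$, which will be the order of the expansion, we put
\begin{equation}\label{eq:parameters}
 (L,\delta)\;=\;\begin{cases}(4n,\ \ed^{-\kappa n})&\text{if }J=0,\\ (2n^3,\ \ed^{-\kappa n\ln n})&\text{if }J>0.\end{cases}
\end{equation}
The constant $\kappa$, and the constant $\mu$ below, are fixed in Lemma~\ref{lem:barrier}. ``For large $n$'' means for $n$ larger than a constant. For every constant $\Const$, we have $L^{\Const}\delta\to0$ as $n\to\infty$.

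Let $B$ be an interval of $L$ sites. We identify it with $\{1,\dots,L\}$ by translation and call $b=L/2$ its center. We say that $B$ is an \emph{$n$-barrier} if the operator $h_L$ built from the potential in $B$ has the following two properties:
\begin{enumerate}
\item[(B1)] $|k\cdot\nu|\ge\delta$ for all $k\in\Z^L$ with $0<|k|\le2n$.
\item[(B2)] For each $i$ there is $x_i\in B$ such that $|\phi_i(x)|\le L^4\ed^{-\mu|x-x_i|}$ for all $x\in B$.
\end{enumerate}
In this section $B$ is an $n$-barrier. We show that the current at its center is a time derivative, up to a very small error. The recursion and the symmetry argument are those of \cite{huveneers,DHP,DGHH}. We carry them out inside $B$, and estimate the terms with a weighted norm.

\subsection{Normal Modes of a Barrier}

Let $H^B$ be obtained from $H$ by setting $w_x=0$ for $x\notin B$. Write $H^B=H_\har+H_\an$ for its quadratic and quartic parts. Then $2H_\har$ equals $p\cdot p+q\cdot h_Lq$ for KG, and $p\cdot h_Lp+q\cdot h_Lq$ for DNLS. Put $\tau_i=\nu_i$ in the first case and $\tau_i=1$ in the second, and define
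\[
 a_i^\pm\;=\;\frac1{\sqrt2}\Big(\tau_i^{1/2}\,\phi_i\cdot q\mp\imag\,\tau_i^{-1/2}\,\phi_i\cdot p\Big).
\]
The $\tau_i$ are bounded above and below by constants. We have $H_\har=\sum_i\nu_ia_i^+a_i^-$ and $\{a_i^+,a_i^-\}=-\imag$, while variables with different indices Poisson commute. For a monomial $\mon=a_{i_1}^{\sigma_1}\cdots a_{i_d}^{\sigma_d}$, it follows that
\begin{equation}\label{eq:diagonal}
 \{H_\har,\mon\}\;=\;\imag\,(k(\mon)\cdot\nu)\,\mon,\qquad k(\mon)_i\;=\;\sum_{l:\,i_l=i}\sigma_l.
\end{equation}
Each polynomial in the variables of $B$ has a unique expansion $f=\sum_\mon f_\mon\mon$ over distinct monomials.

\subsection{The Perturbative Expansion}

Call a polynomial \emph{even} or \emph{odd} according to its parity under $p\mapsto-p$. This map sends $\mon$ to its complex conjugate $\overline\mon$, and $k(\overline\mon)=-k(\mon)$. The functions $H_x$ and $H_\an$ are even, and the bracket of two even functions is odd. In particular $j_b$ is odd.

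If $k(\mon)=0$, then $\overline\mon=\mon$, so $\mon$ does not occur in an odd polynomial. For $f$ real, odd and of degree at most $2n$, property (B1) therefore allows us to define
\[
 \mathcal Rf\;=\;\sum_{\mon:\,k(\mon)\ne0}\frac{\imag f_\mon}{k(\mon)\cdot\nu}\,\mon.
\]
This polynomial is real and even, and $\{H_\har,\mathcal Rf\}=-f$ by \eqref{eq:diagonal}.

Let $j^{(l)}$ be the part of $j_b$ of degree $2l$, which vanishes for $l>3$. Starting from $u^{(0)}=0$, set
\begin{equation}\label{eq:recursion}
 u^{(l)}\;=\;\mathcal R\big(j^{(l)}+\{H_\an,u^{(l-1)}\}\big),\qquad1\le l\le n.
\end{equation}
By induction, the argument of $\mathcal R$ is real, odd and homogeneous of degree $2l$, so the definition makes sense. Let $u_B=u^{(1)}+\dots+u^{(n)}$. For $n\ge3$, summing over $l$ gives $\{H^B,u_B\}=-j_b+\{H_\an,u^{(n)}\}$. Hence
\begin{equation}\label{eq:decomposition}
 j_b\;=\;-\{H,u_B\}+r_B,\qquad r_B\;=\;\{H_\an,u^{(n)}\}+\{H-H^B,u_B\}.
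\end{equation}

\subsection{Bounds on the Expansion}

\begin{proposition}\label{pro:decomposition}
For large $n$, every $n$-barrier $B$ and every configuration with $\max_xH_x\le\delta^4$ satisfy
\[
 |u_B|\;\le\;\delta^{-3}\sum_{x\in B}H_x,\qquad|r_B|\;\le\;\delta^n.
\]
\end{proposition}

\begin{proof}
For $\mon=a_{i_1}^{\sigma_1}\cdots a_{i_d}^{\sigma_d}$, let $\rho(\mon)=\max_l|x_{i_l}-b|$ and $\mathrm{diam}(\mon)=\max_{l,l'}|x_{i_l}-x_{i_{l'}}|$. Define
\[
 \|f\|\;=\;\sum_\mon|f_\mon|\,\ed^{\mu\rho(\mon)}.
\]
By (B2), the coefficient of $a_i^\pm$ in $q_x$ or $p_x$ is at most $\Const L^4\ed^{-\mu|x-x_i|}$ in modulus. There are at most $L^{\Const}$ monomials of degree at most $6$. Since $j_b$ involves only sites within distance $1$ of $b$, and $H_\an$ is a sum of nearest-neighbor terms, we get
\[
 \|j^{(l)}\|\;\le\;L^{\Const},\qquad\sum_\mon|(H_\an)_\mon|\,\ed^{\mu\,\mathrm{diam}(\mon)}\;\le\;L^{\Const}.
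\]
Let $\mon'$ have degree $4$ and $\mon$ have degree at most $2n$. The bracket $\{\mon',\mon\}$ vanishes unless the two monomials share an index. In that case it is a sum of at most $8n$ monomials $\mon''$ with coefficients $\pm\imag$, and $\rho(\mon'')\le\rho(\mon)+\mathrm{diam}(\mon')$. Therefore
\[
 \|\{H_\an,f\}\|\;\le\;L^{\Const}\|f\|\qquad\text{if }\deg f\le2n.
\]
Also $\|\mathcal Rf\|\le\delta^{-1}\|f\|$. So \eqref{eq:recursion} gives $\|u^{(l)}\|\le\delta^{-1}L^{\Const}(1+\|u^{(l-1)}\|)$, and for large $n$,
\begin{equation}\label{eq:norm}
 \|u^{(l)}\|\;\le\;\delta^{-2l},\qquad1\le l\le n.
\end{equation}

Now take a configuration as in the statement and put $a_*=\max_i|a_i^\pm|$. By \eqref{eq:coercive}, $a_*^2\le\Const\sum_{x\in B}H_x\le\Const L\delta^4\le\delta^3$. Thus, for large $n$,
\[
 |u_B|\;\le\;\sum_{l=1}^n(\delta^{-2}a_*^2)^l\;\le\;2\delta^{-2}a_*^2\;\le\;\delta^{-3}\sum_{x\in B}H_x
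\]
and
\[
 |\{H_\an,u^{(n)}\}|\;\le\;L^{\Const}\delta^{-2n}a_*^{2n+2}\;\le\;L^{\Const}\delta^{n+3}\;\le\;\delta^n/2.
\]

It remains to bound $\{H-H^B,u_B\}$. Among the variables of $B$, the function $H-H^B$ involves only $w_1$ and $w_L$, and its derivatives in these variables are bounded by a constant. If $J=0$, induction on \eqref{eq:recursion} shows that $u^{(l)}$ depends only on the $w_x$ with $|x-b|\le l$, so the bracket vanishes. If $J>0$ and $y\in\{1,L\}$, property (B2) gives
\[
 |\nabla_{w_y}a_i^\pm|\;\le\;\Const L^4\ed^{-\mu L/2}\ed^{\mu|x_i-b|}.
\]
With \eqref{eq:norm}, this yields
\[
 |\{H-H^B,u_B\}|\;\le\;\Const L^4\ed^{-\mu L/2}\sum_{l=1}^n2l\,\delta^{-2l}a_*^{2l-1}\;\le\;L^{\Const}\delta^{-1}\ed^{-\mu n^3}.
\]
This is at most $\delta^n/2=\ed^{-\kappa n^2\ln n}/2$ for large $n$.
\end{proof}

\section{Probabilistic Bounds}\label{sec:proba}

Sections~\ref{sec:inputs} to \ref{sec:resonances} prove Theorem~\ref{th:denominators}. There we assume $J>0$, the integer $L$ is not tied to $n$, and we may take $L$ larger than a constant. Dividing $h_L$ by $J$ multiplies the frequencies by a constant, so we may also assume $J=1$. We write $v_x=V_x+2$ for the diagonal entries. The spectrum lies in $\Sigma=[V_-,V_++4]$, and
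\[
 f_k(v)\;:=\;k\cdot\nu\;=\;\sum_ik_iF(\lambda_i(v)),\qquad F(z)=\sqrt z\ \text{ or }\ F(z)=z.
\]
In both cases, $F$ is analytic on the right half-plane and $F'\ge c$ on $\Sigma$.

We will show that some derivative of $f_k$ is at least $L^{-\Const m}$ in modulus. The essential point is that the order of this derivative is bounded independently of $m$ and $L$.

\subsection{Known Results on the Anderson Operator}\label{sec:inputs}

We use three facts, valid for i.i.d.\@ potentials with a bounded, compactly supported density. See \cite{AW} for a textbook treatment.
\begin{enumerate}
\item \emph{Localization} \cite{KS}. There are constants $\Const,\mu$ such that, for all $L,x,y$,
\begin{equation}\label{eq:KS}
 \E\sum_i|\phi_i(x)\phi_i(y)|\;\le\;\Const\ed^{-\mu|x-y|}.
\end{equation}
\item \emph{Minami's estimate} \cite{minami}. An interval $I\subset\R$ contains two or more eigenvalues with probability at most $\Const(L|I|)^2$. Covering $\Sigma$ by $\Const L^3$ overlapping intervals of length $2L^{-3}$, we see that
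\begin{equation}\label{eq:gap}
 \min_{i\ne j}|\lambda_i-\lambda_j|\;\ge\;L^{-3}
\end{equation}
holds with probability at least $1-\Const/L$.
\item \emph{Spectral averaging} \cite{SW}. For fixed $(v_x)_{x\ne y}$ and any Borel set $Z\subset\R$ of Lebesgue measure $|Z|$,
\begin{equation}\label{eq:averaging}
 \int_\R\dd v_y\sum_i\phi_i(y)^2\,1_Z(\lambda_i)\;\le\;|Z|.
\end{equation}
\end{enumerate}

\subsection{A Differential Identity for the Green Function}\label{sec:identity}

Let $\alpha,z,s_0,s_1,\dots$ be indeterminates, and define polynomials by
\begin{equation}\label{eq:pi}
 \pi_{-1}=\alpha,\qquad\pi_0=1,\qquad\pi_{j+1}=(s_j-z)\pi_j-\pi_{j-1}.
\end{equation}
For $j\ge0$, $\pi_j$ is a nonzero polynomial in $\alpha,z,s_0,\dots,s_{j-1}$, of degree at most $1$ in $\alpha$ and at most $j$ in $z$. We consider the differential operators in the variable $\alpha$
\[
 X_j\;=\;\pi_j^2\,\partial_\alpha,\qquad X^\beta\;=\;X_N^{\beta_N}\cdots X_1^{\beta_1}X_0^{\beta_0},
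\]
where $\beta$ belongs to the set $\mathcal B_N$ of multi-indices $(\beta_0,\dots,\beta_N)$ with $1\le|\beta|\le N$.

\begin{lemma}\label{lem:algebra}
There exist $N\ge1$ and real polynomials $P_\beta,Q_\beta$ in $s=(s_0,\dots,s_{N-1})$ such that
\[
 A\;:=\;\sum_{\beta\in\mathcal B_N}P_\beta X^\beta\;\ne\;0\qquad\text{and}\qquad\sum_{\beta\in\mathcal B_N}Q_\beta X^\beta\;=\;zA.
\]
\end{lemma}

The dimension count below is modeled on the classical proof that a domain of polynomial growth satisfies the Ore condition, see \cite{KL}.

\begin{proof}
Let $\K$ be the field of real rational functions of all the $s_j$. Let $\mathcal S_N$ be the $\K$-span of the $X^\beta$ with $\beta\in\mathcal B_N$, and let $d_N$ be its dimension. Each such $X^\beta$ is a combination of $\partial_\alpha,\dots,\partial_\alpha^N$, with coefficients of degree at most $2N$ in $\alpha$ and $2N^2$ in $z$. Hence
\[
 1\;\le\;d_N\;\le\;N(2N+1)(2N^2+1).
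\]
In particular $d_{N+2}\ge\frac{10}9d_N$ cannot hold for all $N$. We fix $N$ such that $r:=d_{N+2}-d_N<d_N/9$. By construction,
\begin{equation}\label{eq:inclusions}
 \mathcal S_N\subset\mathcal S_{N+2},\qquad X_{N+2}\,\mathcal S_N\subset\mathcal S_{N+2}.
\end{equation}

The generators of $\mathcal S_N$ do not involve $s_N$ or $s_{N+1}$. On the other hand,
\[
 \pi_{N+2}\;=\;(s_{N+1}-z)\big((s_N-z)\pi_N-\pi_{N-1}\big)-\pi_N,
\]
so the coefficient of $s_N^2$ in $\pi_{N+2}^2$ is $(s_{N+1}-z)^2\pi_N^2$. We can thus write
\[
 X_{N+2}\;=\;\sum_{i,j=0}^2s_N^is_{N+1}^j\,Y_{ij},\qquad Y_{22}=X_N,\qquad Y_{21}=-2zX_N,
\]
with operators $Y_{ij}$ that do not involve $s_N$ or $s_{N+1}$.

Let $\K_0=\R(s_0,\dots,s_{N-1})$. Let $\mathcal W$ be the space of differential operators in $\alpha$ with coefficients in $\K_0[\alpha,z]$, and let $\mathcal S\subset\mathcal W$ be the $\K_0$-span of the $X^\beta$, $\beta\in\mathcal B_N$. It has dimension $d_N$ over $\K_0$. Define $\K_0$-linear maps
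\[
 T_{ij}:\mathcal S\to\mathcal W/\mathcal S,\quad U\mapsto Y_{ij}U\bmod\mathcal S,\qquad\quad T(\sigma,\tau)=\sum_{i,j=0}^2\sigma^i\tau^j\,T_{ij}.
\]
We represent them by finite matrices over $\K_0$. After extending scalars to $\K$, the matrix $T(s_N,s_{N+1})$ represents $U\mapsto X_{N+2}U\bmod\mathcal S_N$ on $\mathcal S_N$. By \eqref{eq:inclusions} its rank is at most $r$. Its minors of size $r+1$ therefore vanish as polynomials in $s_N,s_{N+1}$, and $T(\sigma,\tau)$ has rank at most $r$ for all real $\sigma,\tau$.

Since $9r<d_N$, the nine maps $T(\sigma,\tau)$ with $\sigma,\tau\in\{-1,0,1\}$ have a common null vector $U\ne0$. By interpolation, $T_{ij}U=0$ for all $i,j$. In particular, $X_NU$ and $zX_NU$ both belong to $\mathcal S$. Moreover $X_NU\ne0$, since its leading coefficient is $\pi_N^2$ times that of $U$. We obtain $A$ by multiplying $X_NU$ by a common denominator.
\end{proof}

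We fix these objects once and for all. They do not depend on any parameter of the problem. We can write
\[
 A\;=\;\sum_{l=1}^dA_l(\alpha,z,s)\,\partial_\alpha^l,\qquad1\le d\le N,
\]
where the $A_l$ are polynomials and $A_d\ne0$.

Let $G(y,y')=(h_L-z)^{-1}(y,y')$, viewed as a rational function of $z$ and $v$. Define $\xi_0=0$, $\xi_1=1$, $\xi_{x+1}=(v_x-z)\xi_x-\xi_{x-1}$, and $\alpha_x=\xi_{x+1}/\xi_x$. Then $\alpha_x$ depends only on $z,v_1,\dots,v_x$, and
\begin{equation}\label{eq:riccati}
 \alpha_1=v_1-z,\qquad\alpha_x=v_x-z-\frac1{\alpha_{x-1}},\qquad\alpha_x(\lambda_i)=\frac{\phi_i(x+1)}{\phi_i(x)}\in\R\cup\{\infty\}.
\end{equation}
Given a site $o$ with $N+2\le o\le L$, we identify $s_j=v_{o-j}$ for $0\le j\le N$, and set
\[
 P\;=\;\sum_{\beta\in\mathcal B_N}P_\beta(s)\,\partial_{s_0}^{\beta_0}\cdots\partial_{s_N}^{\beta_N},\qquad
 Q\;=\;\sum_{\beta\in\mathcal B_N}Q_\beta(s)\,\partial_{s_0}^{\beta_0}\cdots\partial_{s_N}^{\beta_N}.
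\]
These operators act on the potential. Their coefficients are bounded by a constant and do not involve $z$.

\begin{lemma}\label{lem:identity}
For $o\le y\le L$,
\begin{align}
 QG(y,y)\;&=\;z\,PG(y,y),\label{eq:identity}\\
 PG(y,y)\;&=\;\sum_{l=1}^d(-1)^l\,l!\,A_l(\alpha_o,z,s)\,G(y,o)^2\,G(o,o)^{l-1}.\label{eq:PG}
\end{align}
\end{lemma}

\begin{proof}
Restrict $h_L-z$ to $\{o,\dots,L\}$ and replace its $(o,o)$ entry by $\alpha$. Let $\Phi(\alpha)$ be the $(y,y)$ entry of the inverse, which does not involve the $s_j$. By the Schur complement formula, at $\alpha=\alpha_o$ this inverse is the restriction of $G$. So $G(y,y)=\Phi(\alpha_o)$, and
\[
 \Phi^{(l)}(\alpha_o)\;=\;(-1)^l\,l!\,G(y,o)^2G(o,o)^{l-1},\qquad l\ge1.
\]
The ratios $\xi_{o-j}/\xi_o$ satisfy the recursion \eqref{eq:pi} with $\alpha=\alpha_o$. Differentiating \eqref{eq:riccati}, we find
\[
 \frac{\partial\alpha_o}{\partial s_j}\;=\;\frac1{(\alpha_{o-1}\cdots\alpha_{o-j})^2}\;=\;\Big(\frac{\xi_{o-j}}{\xi_o}\Big)^2\;=\;\pi_j^2\big|_{\alpha=\alpha_o}.
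\]
Thus $\partial_{s_j}[\Psi(\alpha_o)]=(X_j\Psi)(\alpha_o)$ whenever the function $\Psi(\alpha)$ does not involve $s_j,s_{j+1},\dots$, and then $X_j\Psi$ does not involve them either. Taking the derivatives in $s_0$ first, then those in $s_1$, and so on, we get
\[
 \partial_{s_0}^{\beta_0}\cdots\partial_{s_N}^{\beta_N}G(y,y)\;=\;(X^\beta\Phi)(\alpha_o).
\]
By Lemma~\ref{lem:algebra}, $PG(y,y)=(A\Phi)(\alpha_o)$ and $QG(y,y)=z(A\Phi)(\alpha_o)$.
\end{proof}

\subsection{Lower Bound on a Derivative of Bounded Order}

Put $D=(N+1)m$. We choose $c$ in Theorem~\ref{th:denominators} so that $D+N+2\le L/2$. We first make sure that the leading term in \eqref{eq:PG} is not too small.

\begin{lemma}\label{lem:generic}
There is a constant $\Const_2$ such that the following holds with probability at least $1-\Const/L$. Whenever $y\ge L/2$ and $\phi_i(y)^2\ge1/L$, we have, with $o=y-D$,
\begin{equation}\label{eq:generic}
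 |\alpha_o(\lambda_i)|\;\le\;L^{\Const_2},\qquad|A_d(\alpha_o(\lambda_i),\lambda_i,s)|\;\ge\;L^{-\Const_2}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $y$. For $0<\theta<1$, let $Z$ be the set of $z\in\Sigma$ for which $|\alpha_o(z)|>1/\theta$ or $|A_d(\alpha_o(z),z,s)|<\theta$. We claim that
\begin{equation}\label{eq:Z}
 \E|Z|\;\le\;\Const\theta^c.
\end{equation}
Let $z$ be uniformly distributed on $\Sigma$, independently of $v$, and let $\zeta=(z,s,\alpha_{o-N})\in\R^{N+2}$. By \eqref{eq:riccati}, conditionally on $z$ and on all potentials other than $v_x$, the variable $\alpha_x$ is a translate of $v_x$. So $\zeta$ and $\alpha_{o-N-1}$ have densities bounded by a constant. As $|\zeta|\le\Const+1/|\alpha_{o-N-1}|$, we also have $\Proba(|\zeta|>R)\le\Const/R$.

For a fixed nonzero polynomial $\Pi$ and $R\ge1$, the set $\{|\zeta|\le R,\ |\Pi(\zeta)|<\theta\}$ has measure at most $\Const R^{\Const}\theta^c$. Indeed, after a linear change of variables, $\Pi$ is a multiple of a polynomial that is monic in the first variable. Taking for $R$ a small power of $1/\theta$, we obtain
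\[
 \Proba\big(|\Pi(\zeta)|\notin[\theta,1/\theta]\big)\;\le\;\Const\theta^c.
\]
The same bound follows for a fixed nonzero rational function, by applying it to the numerator and the denominator. Now $\alpha_o$ is obtained from $\alpha_{o-N}$ by $N$ steps of \eqref{eq:riccati}, that is, by an invertible M\"obius map depending on $(z,s)$. Hence $\alpha_o$ and $A_d(\alpha_o,z,s)$ are nonzero rational functions of $\zeta$, which do not depend on $o$, $m$ or $L$. This proves \eqref{eq:Z}.

The set $Z$ does not depend on $v_y$, because $y>o$. By \eqref{eq:averaging},
\[
 \Proba\big(\exists i:\ \lambda_i\in Z,\ \phi_i(y)^2\ge1/L\big)\;\le\;L\,\E\sum_i\phi_i(y)^21_Z(\lambda_i)\;\le\;\Const L\theta^c.
\]
We sum over $y$ and take $\theta=L^{-3/c}$.
\end{proof}

Let $\mathcal G$ be the event that \eqref{eq:gap} holds, and that the conclusion of Lemma~\ref{lem:generic} holds both for $v$ and for the reflected potential $(v_{L+1-x})_x$. Then $\Proba(\mathcal G)\ge1-\Const/L$.

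\begin{proposition}\label{pro:derivative}
There is a constant $\Const_3$ such that, for $v\in\mathcal G$ and $0<|k|\le m$,
\[
 \gamma\;:=\;\max_{1\le|\beta|\le N+1}|\partial_v^\beta f_k(v)|\;\ge\;L^{-\Const_3m},
\]
where $\beta$ runs over multi-indices in the $L$ variables $v_x$.
\end{proposition}

\begin{proof}
Choose $i$ with $k_i\ne0$, and a site $y_*$ with $\phi_i(y_*)^2\ge1/L$. Reflection leaves $f_k$ and $\gamma$ unchanged, so we may assume $y_*\ge L/2$. We use the operators $P,Q$ attached to $o=y_*-D$. For a rational function $\Psi$ of $z$, define
\[
 \Lambda[\Psi]\;=\;-\sum_jk_j\operatorname*{Res}_{z=\lambda_j}\big(F'(z)\Psi(z)\big).
\]
Set $\Gamma(y,y')=PG(y,y')$, with the value $0$ if one of the arguments is $L+1$, and
\[
 R_y\;=\;\Gamma(y,y),\qquad S_y\;=\;\Gamma(y,y+1).
\]

\emph{Step 1: the first two moments.}
We have $\partial_{v_y}\lambda_j=\phi_j(y)^2$ and
\begin{equation}\label{eq:spectral}
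 G(y,y')\;=\;\sum_j\frac{\phi_j(y)\phi_j(y')}{\lambda_j-z}.
\end{equation}
Hence $\partial_{v_y}f_k=\Lambda[G(y,y)]$. Near $v$, the residues are integrals over fixed small circles, so derivatives in the potential commute with $\Lambda$. With \eqref{eq:identity}, this gives $P\partial_{v_y}f_k=\Lambda[R_y]$ and $Q\partial_{v_y}f_k=\Lambda[zR_y]$ for $y\ge o$. Therefore
\begin{equation}\label{eq:start}
 |\Lambda[R_y]|+|\Lambda[zR_y]|\;\le\;\Const\gamma,\qquad o\le y\le L.
\end{equation}

\emph{Step 2: higher moments.}
The operator $P$ annihilates constants, and commutes with multiplication by $v_y$ for $y>o$. Applying it to $(h_L-z)G=1$ gives
\[
 (v_y-z)\Gamma(y,y')\;=\;\Gamma(y+1,y')+\Gamma(y-1,y'),\qquad o<y\le L.
\]
We take first $y'=y$, and then the difference of the cases $y'=y+1$ and $y'=y-1$. Since $\Gamma$ is symmetric, we find, for $o<y\le L$,
\begin{align}
 zR_y\;&=\;v_yR_y-S_y-S_{y-1},\label{eq:toda1}\\
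 z(S_y-S_{y-1})\;&=\;v_y(S_y-S_{y-1})-R_{y+1}+R_{y-1},\label{eq:toda2}
\end{align}
with $S_L=R_{L+1}=0$. (These are the recursion relations familiar from the Toda hierarchy \cite{teschl}.) For $0\le l\le D$, let
\[
 \eta_l\;=\;\max_{o+l\le y\le L}\big(|\Lambda[z^lR_y]|+|\Lambda[z^lS_y]|\big).
\]
By \eqref{eq:start} and \eqref{eq:toda1}, $|\Lambda[S_y+S_{y-1}]|\le\Const\gamma$ for $y>o$. Descending from $S_L=0$, we get $\eta_0\le\Const L\gamma$. Next, multiplying \eqref{eq:toda1} and \eqref{eq:toda2} by $z^l$ gives
\[
 |\Lambda[z^{l+1}R_y]|+|\Lambda[z^{l+1}(S_y-S_{y-1})]|\;\le\;\Const\eta_l,\qquad o+l+1\le y\le L.
\]
Descending again from $S_L=0$, we get $\eta_{l+1}\le\Const L\eta_l$. As $y_*=o+D$, we conclude that
\begin{equation}\label{eq:moments}
 |\Lambda[z^lR_{y_*}]|\;\le\;(\Const L)^{D+1}\gamma,\qquad0\le l\le D.
\end{equation}

\emph{Step 3: isolating one eigenvalue.}
Let
\[
 \Pi(z)\;=\;(z-\lambda_i)^d\prod_{j\ne i:\,k_j\ne0}(z-\lambda_j)^{N+1}.
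\]
Its degree is at most $D$, and the moduli of its coefficients add up to at most $\Const^D$. By \eqref{eq:moments},
\begin{equation}\label{eq:upper}
 |\Lambda[\Pi R_{y_*}]|\;\le\;L^{\Const m}\gamma.
\end{equation}
Since $P$ has order at most $N$, \eqref{eq:spectral} shows that the poles of $R_{y_*}$ have order at most $N+1$. So only $\lambda_i$ contributes to $\Lambda[\Pi R_{y_*}]$. By \eqref{eq:generic}, $\alpha_o$ is regular at $\lambda_i$. The $l$-th term of \eqref{eq:PG} thus has a pole of order at most $l+1$ there, and only $l=d$ contributes. We obtain
\begin{multline}\label{eq:residue}
 |\Lambda[\Pi R_{y_*}]|\;=\;|k_i|\,F'(\lambda_i)\,d!\,|A_d(\alpha_o(\lambda_i),\lambda_i,s)|\\
 \times\phi_i(y_*)^2\,\phi_i(o)^{2d}\prod_{j\ne i:\,k_j\ne0}|\lambda_i-\lambda_j|^{N+1}.
\end{multline}
Iterating the eigenvalue equation from $o$ to $y_*$, and using \eqref{eq:riccati} and \eqref{eq:generic}, we find
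\[
 L^{-1/2}\;\le\;|\phi_i(y_*)|\;\le\;\Const^D\big(|\phi_i(o)|+|\phi_i(o+1)|\big)\;\le\;\Const^D(1+L^{\Const_2})\,|\phi_i(o)|.
\]
Together with \eqref{eq:gap} and \eqref{eq:generic}, this shows that \eqref{eq:residue} is at least $L^{-\Const m}$. Comparison with \eqref{eq:upper} ends the proof.
\end{proof}

\subsection{Probability of Resonances: Proof of Theorem~\ref{th:denominators}}\label{sec:resonances}

Suppose that $v$ satisfies \eqref{eq:gap}. By analytic perturbation theory, each $\lambda_i$ extends analytically to the complex polydisc $\|v'-v\|_\infty<L^{-3}/4$, on which it moves by at most $L^{-3}/4$. Cauchy's estimates provide a constant $\Const_4\ge4$ such that, for $|k|\le m$,
\begin{equation}\label{eq:cauchy}
 |\partial^\beta f_k(v')|\;\le\;L^{\Const_4}\qquad\text{if }|\beta|\le N+2\text{ and }\|v'-v\|_\infty\le L^{-3}/8.
\end{equation}

Let $\epsilon=L^{-\Const_5m}$, with $\Const_5>\Const_3$ to be chosen. Define $\epsilon_{N+1}=\epsilon$ and $\epsilon_{l-1}=\epsilon_l^3$ for $1\le l\le N+1$. Assume that $v\in\mathcal G$ and that $|f_k(v)|\le\epsilon_0$ for some $0<|k|\le m$. By Proposition~\ref{pro:derivative}, there is a smallest $l\in\{1,\dots,N+1\}$ such that some derivative of $f_k$ of order $l$ exceeds $\epsilon_l$ in modulus. Write this derivative as $\partial_{v_x}\hat f$, where $\hat f=\partial^\beta f_k$ and $|\beta|=l-1$. Then
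\begin{equation}\label{eq:event}
 |\hat f(v)|\le\epsilon_l^3,\qquad|\partial_{v_x}\hat f(v)|>\epsilon_l,\qquad v\text{ satisfies \eqref{eq:gap}}.
\end{equation}

We bound the probability of \eqref{eq:event} for fixed $k,\beta,x$. Freeze all variables but $v_x$, and cut the range of $v_x$ into at most $\Const L^{\Const_4}/\epsilon_l$ intervals of length at most $\epsilon_lL^{-\Const_4}/2$. If one of them contains a point satisfying \eqref{eq:event}, then $|\partial_{v_x}\hat f|\ge\epsilon_l/2$ throughout that interval, by \eqref{eq:cauchy}. The part of it where $|\hat f|\le\epsilon_l^3$ then has length at most $4\epsilon_l^2$. So \eqref{eq:event} has probability at most $\Const L^{\Const_4}\epsilon_l\le\Const L^{\Const_4}\epsilon$.

There are at most $(2L+1)^m$ choices for $k$ and $(L+1)^{N+1}$ choices for $(\beta,x)$. If $\Const_5$ is large enough, the union of all the events \eqref{eq:event} has probability at most $1/L$. Since $\Proba(\mathcal G^c)\le\Const/L$ and $\epsilon_0=L^{-3^{N+1}\Const_5m}$, Theorem~\ref{th:denominators} follows.\qed

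\subsection{Abundance of Barriers}

We return to general $J\ge0$, with $L$ and $\delta$ given by \eqref{eq:parameters}.

\begin{lemma}\label{lem:barrier}
The constants $\kappa$ and $\mu$ can be chosen so that, for large $n$, a given interval of $L$ sites is an $n$-barrier with probability at least $1/2$.
\end{lemma}

\begin{proof}
Let $J=0$. Then (B2) holds with $x_i=i$ and $\mu=1$. The $\nu_i$ are independent and have a bounded density, so $\Proba(|k\cdot\nu|<\delta)\le\Const\delta$ for each $k\ne0$. The number of $k\in\Z^L$ with $|k|\le2n$ is at most $2^L\binom{L+2n}{2n}\le2^{10n}$. Hence $\kappa=8$ suffices.

Let $J>0$. Theorem~\ref{th:denominators} with $m=2n$ gives (B1) for $\kappa=8\Const_1$, with probability at least $1-\Const/L$. Take $\mu$ from \eqref{eq:KS}. By Markov's inequality,
\[
 \sum_{x,y}\sum_i\ed^{\mu|x-y|}|\phi_i(x)\phi_i(y)|\;\le\;L^3
\]
with probability at least $1-\Const/L$. This implies (B2) if we choose $x_i$ with $\phi_i(x_i)^2\ge1/L$.
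\end{proof}

Set
\[
 T_n\;=\;\delta^{-n/2},\qquad\ell\;=\;n^4L,\qquad I_i\;=\;\{i\ell+1,\dots,(i+1)\ell\},\quad i\in\Z.
\]
Let $\Omega_n$ be the event that every $I_i$ meeting $[-T_n^2,T_n^2]$ contains an $n$-barrier.

\begin{proposition}\label{pro:Omega}
For every $a>0$, we have $\sum_{n\ge3}T_n^a\,\Proba(\Omega_n^c)<\infty$.
\end{proposition}

\begin{proof}
Each $I_i$ consists of $n^4$ disjoint intervals of length $L$, with independent potentials. By Lemma~\ref{lem:barrier}, $\Proba(\Omega_n^c)\le3T_n^2\,2^{-n^4}$ for large $n$. On the other hand, $\ln T_n\le\Const n^2\ln n$.
\end{proof}

\section{Concluding the Proof}\label{sec:conclusion}

We show that a state with small maximum keeps a small maximum for a long time, in both directions of time. We then apply this backwards from time $t$.

\subsection{Stability of States with a Small Maximum}

\begin{proposition}\label{pro:stability}
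Let $n$ be large, and consider a potential with values in $[V_-,V_+]$ for which every $I_i$, $i\in\Z$, contains an $n$-barrier. If a solution in $\ell^2$ satisfies $M(t)\le\delta^9$ at some time $t$, then $M(s)\le\delta^4$ whenever $|s-t|\le T_n$.
\end{proposition}

\begin{proof}
Choose a barrier $B_i\subset I_i$ with center $b_i$, and let
\[
 e_i\;=\;\sum_{b_i\le x<b_{i+1}}H_x.
\]
This sum has at most $2\ell$ terms, and $\dot e_i=j_{b_i}-j_{b_{i+1}}$ by \eqref{eq:continuity}. Fix $i_0\in\Z$, put $\theta=\delta^3/8$ and $\chi_i=(1-\theta)^{|i-i_0|}$, and define
\[
 \mathcal E\;=\;\sum_i\chi_ie_i,\qquad\mathcal F\;=\;\mathcal E+\sum_i(\chi_i-\chi_{i-1})\,u_{B_i}.
\]
Along the solution, $e_i$, $u_{B_i}$ and their time derivatives are bounded uniformly in $i$, by \eqref{eq:coercive} and \eqref{eq:norm}. Since $\chi$ is summable, we may differentiate term by term. Summation by parts and \eqref{eq:decomposition} give
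\[
 \dot{\mathcal F}\;=\;\sum_i(\chi_i-\chi_{i-1})\,r_{B_i}.
\]
We have $|\chi_i-\chi_{i-1}|\le2\theta\min\{\chi_{i-1},\chi_i\}$ and $\sum_i|\chi_i-\chi_{i-1}|=2$. Moreover $\sum_{x\in B_i}H_x\le e_{i-1}+e_i$. At any time when $M\le\delta^4$, Proposition~\ref{pro:decomposition} therefore yields
\[
 |\mathcal F-\mathcal E|\;\le\;2\theta\delta^{-3}\sum_i(\chi_{i-1}e_{i-1}+\chi_ie_i)\;=\;\frac{\mathcal E}2,\qquad|\dot{\mathcal F}|\;\le\;2\delta^n.
\]

Suppose that $|s-t|\le T_n$ and that $M\le\delta^4$ between the times $t$ and $s$. Since $\mathcal E(t)\le(2/\theta)\,2\ell\,\delta^9=32\ell\delta^6$, we get, for large $n$,
\[
 e_{i_0}(s)\;\le\;\mathcal E(s)\;\le\;2\mathcal F(s)\;\le\;3\mathcal E(t)+4T_n\delta^n\;\le\;96\ell\delta^6+4\delta^{n/2}\;\le\;\delta^5.
\]
As $i_0$ is arbitrary, $M(s)\le\delta^5$. By continuity, $M$ cannot reach the value $\delta^4$ on $[t-T_n,t+T_n]$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}

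Define
\[
 \randomt^*\;=\;3+\sup\{T_n:\ n\ge3,\ \Omega_n\text{ does not occur}\},\qquad\sup\varnothing=0.
\]
It depends only on the disorder, and all its moments are finite by Proposition~\ref{pro:Omega}.

Consider a solution $w$ as in the theorem and a time $t\ge\max\{\randomt^*,t_0\}$. Let $n$ be such that $T_{n-1}<t\le T_n$. By the choice of $t_0$, we may assume that $n$ exceeds any given deterministic threshold depending on $x_0,E_0,E_1$. Since $T_n\ge\randomt^*$, the event $\Omega_n$ occurs. We claim that
\begin{equation}\label{eq:final}
 M(t)\;>\;\delta^{10}.
\end{equation}

Assume the contrary. Let $\tilde V$ be equal to $V$ on each $I_i$ that meets $[-T_n^2,T_n^2]$. On each remaining $I_i$, let it be a translated copy of $V$ on $\{1,\dots,\ell\}$. For $\tilde V$, every $I_i$ contains an $n$-barrier. Let $\tilde w$ be the solution with potential $\tilde V$ such that $\tilde w(t)=w(t)$, and let $\tilde M$ be the maximum of its local energies. Then
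\[
 \tilde M(t)\;\le\;(V_+/V_-)\,M(t)\;\le\;\delta^9.
\]
Proposition~\ref{pro:stability} gives $\tilde M(0)\le\delta^4$. By \eqref{eq:coercive} and Lemma~\ref{lem:cone} with $R=T_n^2$,
\[
 |w_x(0)|\;\le\;\Const\delta^2+\ed^{KT_n+|x_0|+1-T_n^2},\qquad x\in\{x_0,x_0+1\}.
\]
The right-hand side is deterministic and tends to $0$ as $n\to\infty$. For $n$ above a threshold depending on $x_0,E_0,E_1$, this contradicts $H_{x_0}(0)\ge E_0$. So \eqref{eq:final} holds.

It remains to express $\delta$ in terms of $t$, using $t>T_{n-1}$. If $J=0$, then $\ln t\ge cn^2$, and so $\ln(1/\delta)=\kappa n\le\Const\sqrt{\ln t}$. If $J>0$, then $\ln t\ge cn^2\ln n$ and $\ln\ln t\ge\ln n$ for large $n$, and so
\[
 \ln(1/\delta)\;=\;\kappa n\ln n\;\le\;\Const\sqrt{\ln t\,\ln\ln t}.
\]
In both cases, \eqref{eq:final} gives $M(t)\ge\ed^{-\Const_0\Theta(t)}$.\qed

\end{document}
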